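\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cN}{\mathcal N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\begin{document}
\title[$R$-equivalence on Severi--Brauer fibrations]{$R$-equivalence on conic bundles and Severi--Brauer fibrations over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We determine $R$-equivalence on Severi--Brauer fibrations over the $p$-adic projective line, and in particular on conic bundle surfaces, when $p$ is large compared with the number of degenerate fibres and the exponent of the generic fibre. The reduction is arbitrary. Two points are $R$-equivalent exactly when an analytic path in a descent variety joins the fibres above them, and this can be read off from an explicit finite graph. We compare the answer with \'etale homotopy equivalence. We also show that over every number field $R$-equivalence on del Pezzo surfaces of degree two is not determined by local $R$-equivalence and \'etale homotopy equivalence together.
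\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field $K$ of characteristic zero. Two points of $X(K)$ are $R$-equivalent, in the sense of Manin, if a chain of $K$-morphisms $\PP^1\to X$ joins them. They are $H$-equivalent if they define the same homotopy fixed point of the relative \'etale homotopy type of Harpaz and Schlank \cite{HS}. The first relation implies the second. In \cite{Pa} P\'al computed $H$-equivalence over local fields. Over $\mathbb R$ its classes are the connected components of $X(\mathbb R)$. Over a $p$-adic field it is \'etale--Brauer equivalence, which for rationally connected $X$ is just Brauer equivalence.

For rationally connected $X$ Koll\'ar \cite{Ko1} proved that the real $R$-equivalence classes are also the connected components, and that the $p$-adic ones are open and finite in number. What the $p$-adic classes are has remained unknown even for conic bundle surfaces. The known cases are those of good reduction (see \cite{KS} and \cite{Ko2}) and those with at most five degenerate geometric fibres, where the universal torsor separates the classes (see \cite{CSS}, \cite{CSk} and \cite{TZ}). Our main result covers any number of degenerate fibres and any type of reduction.

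Let $\pi:X\to\PP^1_K$ be a Severi--Brauer fibration, that is, a morphism whose generic fibre is a Severi--Brauer variety, and let $\alpha\in\Br(K(t))$ be the class of this fibre. Let $x,y\in X(K)$ lie in distinct fibres, above the open set where $\pi$ is a Severi--Brauer scheme. Over a $p$-adic field it is enough to treat such pairs, since the classes are open. We choose the coordinate $t$ so that $\pi(x)=0$ and $\pi(y)=\infty$. Let $\Sigma\subset\overline K^*$ be a non-empty finite Galois-stable set outside which $\alpha$ is unramified. For $b\in\Sigma$ the residue of $\alpha$ at $b$ cuts out a cyclic extension $L_b|K(b)$. Let $L$ be the compositum of the $L_b$, and let $V$ be the $K$-variety
$$\xi_0-b\xi_1=\Nm_{L_b/K(b)}(\eta_b),\qquad(\xi_0,\xi_1)\neq(0,0),$$
with one equation and one $L_b$-valued variable $\eta_b$ for each Galois orbit in $\Sigma$. It maps to $\PP^1$ by $t=\xi_0/\xi_1$. This is the descent variety of Colliot-Th\'el\`ene and Sansuc (see section 2.6 of \cite{CS2}). By a path in a $p$-adic variety we mean an analytic morphism into it from a neighbourhood of the segment $[0,\infty]$ of the Berkovich projective line.

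\begin{thm}\label{main} For all integers $n\geq1$ and $h\geq2$ there is a number $q_0(n,h)$ with the following property. Assume that $|\Sigma|\leq n$ and $h\alpha=0$. Assume that $K$ is a finite extension of $\mathbb Q_p$, where $p>n+1$ and $p\nmid h$, and that its residue field has at least $q_0(n,h)$ elements. Then the following are equivalent:
\begin{enumerate}
\item[$(i)$] the points $x$ and $y$ are $R$-equivalent,
\item[$(ii)$] there is a path in $V$ from a point above $0$ to a point above $\infty$,
\item[$(iii)$] the initial and the final state of Definition \ref{states} are joined by a chain of links.
\end{enumerate}
The implications $(i)\Rightarrow(ii)\Rightarrow(iii)$ do not need the bound on the residue field.
\end{thm}

For given $n$ and $h$ the theorem applies to every $p$-adic field, apart from finitely many $p$. We do not treat wild ramification or small residue fields. Condition $(ii)$ is a $p$-adic counterpart of the description by connected components over $\mathbb R$. Condition $(iii)$ is a finite computation. There are at most $(2n+1)h^2$ states, and the links are norm conditions on the differences of the points of $\Sigma\cup\{0\}$. We can therefore compare the two equivalence relations:

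\begin{thm}\label{compare} The following hold.
\begin{enumerate}
\item[$(a)$] In the situation of Theorem \ref{main} assume that $L|K$ is cyclic or that $\Sigma\subset K$. Then $x$ and $y$ are $R$-equivalent if and only if they are $H$-equivalent.
\item[$(b)$] Over every $p$-adic field with $p$ odd there is a conic bundle surface with six degenerate geometric fibres on which $R$-equivalence is strictly finer than $H$-equivalence.
\end{enumerate}
\end{thm}

Over a number field P\'al's Homotopy Section Principle (HSP) asserts, among other things, that the two relations agree, and he verified it for generalised Ch\^atelet surfaces. For geometrically rational surfaces this assertion is tied to the question of Colliot-Th\'el\`ene and Sansuc whether $X(K)/R\to CH_0(X)$ is injective. Scavia, Tschinkel and Zhang \cite{STZ} recently found counterexamples to injectivity over $\mathbb Q(t)$ and $\mathbb Q_p(t)$, and left the case of number fields open. In view of part $(b)$ one might try to repair HSP by adding the local $R$-equivalence classes to the homotopy fixed point. This is not enough:

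\begin{thm}\label{global} Over every number field $K$ there is a del Pezzo surface of degree two with two rational points which are rationally equivalent, $H$-equivalent, and $R$-equivalent over every completion of $K$, but not $R$-equivalent over $K$.
\end{thm}

The main work is the construction of a rational curve from a chain of links. As in \cite{Ya} and \cite{Bo} we look for a base change $\PP^1\to\PP^1$ which kills $\alpha$. We assemble it by analytic patching, in the manner of Harbater \cite{Ha}, from pieces found over the residue field. The Lang--Weil estimates were used to produce rational curves in \cite{KS}, and our monodromy computation is modelled on those for Schinzel's hypothesis over large finite fields (see \cite{BS}). The pieces cannot kill $\alpha$ by themselves. We arrange that the remaining ramification lies in discs defined over highly ramified fields, and remove these by an induction. In the opposite direction we follow a rational function along the Gauss valuations, a device also used in section 3 of \cite{STZ}. The language of clusters is taken from \cite{DDMM}.

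\begin{cont} The second section defines the finite graph. In the third we show that a rational curve gives a path and a path gives a chain of links. The fourth section constructs the pieces, and in the fifth we patch them together and finish the proof of Theorem \ref{main}. Theorems \ref{compare} and \ref{global} are proved in the sixth and the seventh section.
\end{cont}

\section{Basic definitions}

\begin{notn} Until the last section $K$ is a finite extension of $\mathbb Q_p$ with residue field $k$, and $p\nmid h$. Let $v$ be the valuation of $\overline K$ with $v(K^*)=\mathbb Z$. For a finite extension $M|K$ let $\Gamma_M=\Gal(\overline K|M)$ and let $e(M/K)$ be the ramification index. We write $f\approx g$ if $v(f/g-1)>0$. For functions this is required at every point of the set under discussion. Analytic spaces are those of Berkovich \cite{Be}. The segment $[0,\infty]$ in the line with coordinate $w$ consists of $0$, $\infty$ and the Gauss valuations
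$$v_r\Big(\sum c_iw^i\Big)=\min_i\,(v(c_i)+ir)\qquad(r\in\mathbb R).$$
Let $\chi_b:\Gamma_{K(b)}\to\mathbb Q/\mathbb Z$ be the residue of $\alpha$ at $b\in\Sigma$. It may be zero, so we can keep the same $\Sigma$ when we extend $K$. Put $\Sigma^+=\Sigma\cup\{0,\infty\}$. The extension $L|K$ is Galois of degree dividing $n!\,h^n$.
\end{notn}

\begin{defn}\label{normgroup} For $D\subseteq\Sigma^+$ let $K_D\subseteq L$ be the fixed field of the stabiliser of $D$ in $\Gamma_K$. For a finite extension $M|K_D$ let $o(D,M)$ be the least common multiple of the orders of the characters $\chi_b|_{\Gamma_{M(b)}}$, where $b\in D\cap\Sigma$. It divides $h$. Let $\cN(D)\subseteq K_D^*$ be the subgroup generated by the elements
$$\Nm_{M/K_D}(\beta)^{o(D,M)}\qquad(\beta\in M^*)$$
for all such $M$. As $o(D,M)=o(D,M\cap L)$, the fields $M\subseteq L$ suffice. The group $\cN(D)$ contains all $h$-th powers, and hence all elements $\approx1$.
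\end{defn}

\begin{defn} From here to the end of the fifth section, except in Lemmas \ref{curvepath} and \ref{key}, assume that $p>n+1$. Then $p$ is odd and prime to $[L:K]$. A \emph{cluster} is a non-empty intersection $\fs$ of $\Sigma\cup\{0\}$ with a closed disc in $\overline K$. It is \emph{proper} if $|\fs|\geq2$, and \emph{rational} if it is $\Gamma_K$-stable. Its \emph{depth} $\rho(\fs)\in v(L^*)\cup\{\infty\}$ is the minimum of $v(b-b')$ for $b,b'\in\fs$. Its \emph{centre} $z(\fs)$ is the mean of its elements. Since $p\nmid|\fs|$, the centre lies in the smallest disc containing $\fs$.

The \emph{children} of a proper cluster $\fp$ are the maximal clusters strictly contained in it, and $\fp$ is their \emph{parent}. To a cluster $\fs$ with parent $\fp$ we attach the annulus
$$A(\fs)=\{\rho(\fp)<v(t-z(\fs))<\rho(\fs)\}.$$
For $\fs=\Sigma\cup\{0\}$ we take $-\infty$ as the lower bound. These annuli do not meet $\Sigma^+$. Their skeletons are the edges of the tree spanned by $\Sigma^+$, whose branch points correspond to the proper clusters.

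Write $\fs^c=\Sigma^+-\fs$. The \emph{directions} at a proper cluster $\fp$ are its children and the set $\fp^c$. We attach to a direction $D$ the linear form $\ell_D=\xi_0-z(D)\xi_1$ if $D$ is a child, and $\ell_D=\xi_1$ if $D=\fp^c$.
\end{defn}

\begin{defn}\label{states} A \emph{state} is a pair $S=(\fs,c)$, where $\fs$ is a rational cluster and $c\in K^*/K^{*h}$. It is \emph{adjacent} to a rational proper cluster $\fp$ if $\fs$ is $\fp$ or a child of $\fp$. In this case for each direction $D$ at $\fp$ we define $\gamma_D(S)\in K_D^*/\cN(D)$ by
$$\gamma_D(S)=\begin{cases}1&\text{if $D=\fp^c$,}\\ c&\text{if $D\subseteq\fs$,}\\ z(\fs)-z(D)&\text{otherwise.}\end{cases}$$
Two states $S,S'$ adjacent to $\fp$ are \emph{linked at} $\fp$ if there is a $\mu\in K^*$ such that
$$\gamma_D(S')=\mu\,\gamma_D(S)\quad\text{in $K_D^*/\cN(D)$}$$
for every direction $D$ at $\fp$. The \emph{initial state} is $(\{0\},1)$ and the \emph{final state} is $(\Sigma\cup\{0\},1)$.
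\end{defn}

\begin{rem}\label{meaning} On $A(\fs)$ we have $\ell_D(t,1)\approx t-z(\fs)$ if $D\subseteq\fs$. For the other directions $\ell_D(t,1)$ is $\approx$ the constant in the definition. So $\gamma_D(\fs,c)$ is the leading coefficient of $\ell_D(t,1)$ along a map into $A(\fs)$ with $t-z(\fs)\approx cw^m$. Note also that $\cN(\{0\})=\cN(\{\infty\})=K^*$. Hence any two states with cluster $\{0\}$ are linked, and so are any two states with cluster $\Sigma\cup\{0\}$.
\end{rem}

\section{Leading terms along a path}

\begin{lemma}\label{curvepath} Let $F,G$ be coprime binary forms over $K$ of the same positive degree such that $(F:G):\PP^1\to\PP^1$ lifts to $X$. Then for every $b\in\Sigma$ the form $F-bG$ is a constant multiple of the norm of a form over $L_b$. Moreover $(i)$ implies $(ii)$ in Theorem \ref{main}.
\end{lemma}
\begin{proof} The pull-back of $\alpha$ vanishes, and so do its residues. So the multiplicity of $F-bG$ at a closed point of $\PP^1_{K(b)}$ is divisible by the order of $\chi_b$ over the residue field of that point. This order is the relative degree of each point of $\PP^1_{L_b}$ above it. Hence the divisor of $F-bG$ is a norm, which is the first claim.

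Over a local field $R$-equivalent points of a smooth projective rationally connected variety lie on a single rational curve (Theorem 23 of \cite{Ko2}, applied to the product with $\PP^1$). So if $(i)$ holds, there is a morphism $\PP^1\to X$ sending $0,\infty$ to $x,y$. Write its projection as $F/G$, where $F,G\in K[w]$ are coprime and $F$ is monic. Then $\deg G<\deg F$, and $F-bG=\Nm_{L_b/K(b)}(H_b)$ with $H_b$ monic. Divide $F$ and $G$ by $(1+w)^{\deg F}$, and $H_b$ by $(1+w)^{\deg H_b}$. We get a morphism $\PP^1-\{-1\}\to V$, and it is the required path.
\end{proof}

\begin{notn} Let $\mathcal R$ be the group $\overline K^*/\!\approx$. For $f\in\overline K(w)^*$ let $\Delta(f)$ be the image in $\mathcal R$ of the divisor of $f$ on $\mathbb G_m$. For irrational $r$ we have $f\approx cw^i$ at $v_r$ for some monomial $cw^i$, and we let $\lambda_r(f)\in\mathcal R$ be the class of $c$. By factoring $f$ we see that for irrational $r<r'$
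\begin{equation}\label{product}
\lambda_{r'}(f)/\lambda_r(f)=\prod_{r<v(\omega)<r'}(-\omega)^{m(\omega)},
\end{equation}
where $m(\omega)$ is the multiplicity of $\omega$ in $\Delta(f)$. The part of $\Delta(f)$ of valuation $r$ is the divisor of the reduction of $f$ at $v_r$. So it does not change, and neither does $\lambda_r(f)$, if we replace $f$ by a function which is $\approx f$ at $v_r$.

By a \emph{germ} we mean a non-zero meromorphic function on a connected neighbourhood of $[0,\infty]$, defined over a finite extension of $K$. Rational functions are dense in the completed residue field at $v_r$, so near $v_r$ every germ is $\approx$ a rational function over the same field. Therefore $\Delta$ and $\lambda_r$ are defined for germs, and (\ref{product}) holds for them by the compactness of $[r,r']$.
\end{notn}

\begin{lemma}\label{key} Let $D\subseteq\Sigma^+$, let $r<r'$ be irrational, and let $P$ be a germ over $K_D$. Assume that for every $b\in D\cap\Sigma$ there are a constant $\kappa_b$ and a germ $H_b$ over $L_b$ such that $P\approx\kappa_b\Nm_{L_b/K(b)}(H_b)$ at $v_s$ for every $s\in[r,r']$. Then $\lambda_{r'}(P)/\lambda_r(P)$ lies in $\cN(D)$.
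\end{lemma}
\begin{proof} Let $\omega\in\mathcal R$ have valuation between $r$ and $r'$. Let $m$ be its multiplicity in $\Delta(P)$ and let $\Gamma_M$ be its stabiliser in $\Gamma_{K_D}$. For every $b$ as above $m$ is the sum over $\sigma\in\Gal(L_b|K(b))$ of the multiplicity of $\omega$ in $\Delta(\sigma H_b)$. The summand is constant on the cosets of the image of $\Gamma_{M(b)}$. Hence $o(D,M)$ divides $m$.

The obstruction to representing $-\omega$ by an element of $M^*$ lies in the first cohomology of a finite Galois group with coefficients in a group of principal units. So it is killed by a power of $p$. Therefore the contribution of the $\Gamma_{K_D}$-orbit of $\omega$ to (\ref{product}), raised to some power of $p$, is represented by $\Nm_{M/K_D}(\beta)^m\in\cN(D)$ for some $\beta\in M^*$. The claim follows, because $K_D^*/\cN(D)$ is killed by $h$, which is prime to $p$.
\end{proof}

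\begin{prop}\label{necessity} Condition $(ii)$ of Theorem \ref{main} implies condition $(iii)$.
\end{prop}
\begin{proof} Let $(F,G,(H_b)_b)$ be the path and put $\phi=F/G$. For every rational cluster $\fs$ which is either proper or $\{0\}$ choose an irrational $\delta(\fs)$ between the two bounds defining $A(\fs)$, and consider the disc $\{v(t-z(\fs))>\delta(\fs)\}$. These discs are nested or disjoint as the clusters are, and their boundaries are disjoint. Call $r$ a \emph{crossing} of $\fs$ if $v_r(\phi-z(\fs))=\delta(\fs)$. The left side is continuous and piecewise affine in $r$, it is rational when $r$ is, and its limits at $\pm\infty$ are rational or infinite. So there are finitely many crossings and they are irrational. To a crossing $r$ of $\fs$ we attach the state $(\fs,\lambda_r(\phi-z(\fs)))$. The largest crossing belongs to $\{0\}$ and the smallest to $\Sigma\cup\{0\}$. By Remark \ref{meaning} it is enough to link the states $S,S'$ of two consecutive crossings $r<r'$.

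If between $r$ and $r'$ the path stays inside the disc of $\{0\}$, or outside the disc of $\Sigma\cup\{0\}$, this follows from the same remark. Otherwise it stays inside the disc of a rational proper cluster $\fp$ and outside all the smaller discs contained in it, and $S,S'$ are adjacent to $\fp$. Let $D$ be a direction at $\fp$, let $b\in D\cap\Sigma$ and let $s\in[r,r']$. We claim that at $v_s$ the germ $F-bG$ is $\approx$ a multiple of $\ell_D(F,G)$ by a constant independent of $s$.

This is trivial if $D=\{b\}$. If $D=\fp^c$, then $v_s(\phi-z(\fp))\geq\delta(\fp)>v(b-z(\fp))$, and so $F-bG\approx(z(\fp)-b)G$. If $D$ is a proper child, it is enough to see that $v_s(\phi-z(D))<\rho(D)$. For rational $D$ the left side is at most $\delta(D)$. Otherwise choose $\sigma\in\Gamma_K$ with $\sigma D\neq D$. Since $\phi$ is defined over $K$ and $v_s$ is Galois-invariant, the functions $\phi-z(D)$ and $\phi-z(\sigma D)$ have the same valuation. It is at most the valuation of their difference, which is $\rho(\fp)<\rho(D)$. The claim is proved.

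By Lemma \ref{key} the leading coefficients of $\ell_D(F,G)$ at $r$ and $r'$ agree modulo $\cN(D)$. By Remark \ref{meaning} they are $\lambda_r(G)\gamma_D(S)$ and $\lambda_{r'}(G)\gamma_D(S')$. So $S$ and $S'$ are linked at $\fp$.
\end{proof}

\section{Rational functions with prescribed fibres}

\begin{notn}\label{geometric} Let $N$ and $a_0$ be positive integers with $p\nmid N$. Over $\overline k$ consider the affine space of pairs $(f,g)$ of polynomials in $Z=W^N$ with constant term $1$, and with given degrees and leading coefficients. Assume that $g$ and $W^{a_0}f$ have different degrees in $W$. Let $(P_i)$ be the list consisting of $f$, $g$ and finitely many polynomials $g-\theta_iW^{a_0}f$, where the $\theta_i\in\overline k^*$ are distinct modulo $\{\zeta^{a_0}\mid\zeta^N=1\}$. Put $N_i=N$ for the first two and $N_i=\gcd(N,a_0)$ for the others. Then $P_i$ is a polynomial in $W^{N_i}$ with constant term $1$ and with a fixed leading term.

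Fix integers $1\leq m_{il}\leq h$ such that $N_i\sum_lm_{il}=\deg_WP_i$, and such that for each $i$ at least two of them are $1$. Let $Y$ be the variety of tuples $(f,g,(W_{il}))$ such that the $W_{il}^N$ are non-zero and pairwise distinct, and
$$P_i=\prod_l\big(1-(W/W_{il})^{N_i}\big)^{m_{il}},\qquad\prod_lW_{il}^{m_{il}}=\kappa_i.$$
Here the $\kappa_i$ are constants for which the second equation makes the leading coefficients in the first one agree. Let $R$ be the number of pairs $(i,l)$ with $m_{il}>1$.
\end{notn}

\begin{lemma}\label{irreducible} If the degrees of $f$ and $g$ in $Z$ exceed $(R+2)(h+1)$, then $Y$ is non-empty and irreducible.
\end{lemma}
\begin{proof} By the assumption we can prescribe the Taylor expansions of $f$ and $g$ up to order $h$ at any $R+2$ non-zero values of $Z$. Fix the $W_{il}$ with $m_{il}>1$, and call their $N$-th powers the special values of $Z$. The pairs $(f,g)$ for which each $P_i$ vanishes at these points to order at least $m_{il}$ form an affine space $\mathcal A$. As the fixed points vary, these spaces form an affine bundle over an irreducible base.

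Let $\mathcal A^0\subseteq\mathcal A$ be the open set where $f$ and $g$ are coprime, the prescribed zeros have exactly the prescribed order, and all other zeros of the $P_i$ are simple. It is non-empty. Indeed at a special value each failure is a proper closed condition, and at any other value a common zero or a double zero imposes two independent conditions. Call two zeros of $P_i$ associated if their ratio is an $N_i$-th root of unity. When $f$ and $g$ are coprime, two zeros of members of our list have the same $N$-th power only if they are associated zeros of the same member, by the assumption on the $\theta_i$. So the fibre of $Y$ which we consider is a finite \'etale cover of $\mathcal A^0$. A point of it above $(f,g)$ is a choice, for each $i$, of an ordered system of representatives, with given product, of the classes of simple zeros of $P_i$. It is enough to show that the monodromy group is transitive on these choices.

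For two non-associated simple zeros $W',W''$ of $P_i$ consider the reflection which exchanges $\zeta W'$ and $\zeta W''$ whenever $\zeta^{N_i}=1$, and fixes all other zeros of all the members. For fixed $i$ these reflections generate the group of monomial matrices whose non-zero entries are $N_i$-th roots of unity with product $1$. This group is transitive on the choices for $P_i$. So we only need to show that every reflection lies in the monodromy group.

Take a general $(f,g)\in\mathcal A$ for which $P_i$ has a double zero at a new point $W_*$. By the count above it has no other degeneration. Move it along a line in $\mathcal A$ on which $P_i(W_*)$ is not constant. As $p$ is odd, the local monodromy is a reflection belonging to $P_i$. Next consider the tuples $(f,g,W',W'')$ where $(f,g)\in\mathcal A$, the values $W'^N,W''^N$ are distinct and not special, and $P_i(W')=P_i(W'')=0$. They form an affine bundle over an open subset of $\mathbb G_m^2$, which is irreducible. So the monodromy group is transitive on the pairs $(W',W'')$, and by conjugation it contains every reflection.
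\end{proof}

\begin{notn}\label{vertex} Let $u\in K(t)$ be a coordinate on $\PP^1$ and let $\rho\in v(L^*)$. Let $D_0$ and $D_\infty$ be the parts of $\Sigma^+$ in the discs $\{v(u)>\rho\}$ and $\{v(u)<\rho\}$. We assume that $D_0\neq\emptyset$, but $D_\infty$ may be empty. Divide the rest of $\Sigma^+$ into parts $D$ according to the image of $u$ in $\mathcal R$. Such a part lies in the disc $\{u\approx u_D\}$, where $u_D\in K_D$ is the mean of $u$ over $D$. For every part $D$, including $D_0$ and $D_\infty$, let $B(D)$ denote its disc.

Let $N$ be a multiple of $e(L/K)$ dividing $h\,e(L/K)$. For $c_0,c_1,\mu\in K^*$ put $a_i=N(\rho-v(c_i))$, and assume that $0<a_0\leq4hN$ and $0<|a_1|\leq4hN$. Put
$$\nu_{D_0}=\mu c_0/c_1,\qquad\nu_{D_\infty}=\mu,\qquad
\nu_D=\begin{cases}-\mu u_D/c_1&\text{if $a_1>0$,}\\ \mu&\text{if $a_1<0$}\end{cases}$$
for the other parts $D$.
\end{notn}

\begin{prop}\label{piece} There is a $q_0(n,h)$ such that if $|k|\geq q_0(n,h)$ and $\nu_D\in\cN(D)$ for every part $D$, then there is a $\phi\in K(w)$ with the following properties.
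\begin{enumerate}
\item[$(a)$] We have $u\circ\phi\approx c_0w^{a_0}$ where $v(w)>1/N$, and $u\circ\phi\approx c_1w^{a_1}$ where $v(w)<1/N$.
\item[$(b)$] Let $U=\{w\approx w_0\}$ be a disc with $v(w_0)=1/N$ whose image meets $\Sigma$, and let $\Gamma_M$ be its stabiliser. Then $e(M/K)=N$, the disc $U$ has an $M$-point, and $\phi$ maps it onto some $B(D)$ with a degree $m$ such that $o(D,M)\mid m\mid h$.
\item[$(c)$] If $\nu_{D_0}\in\Nm_{L/K}(L^*)$, then $m=1$ whenever $D=D_0$.
\end{enumerate}
\end{prop}
\begin{proof} In this proof bounded means bounded in terms of $n$ and $h$, and $D$ runs through representatives of the $\Gamma_K$-orbits of parts. Write
$$\nu_D=\prod_{K_D\subseteq M\subseteq L}\Nm_{M/K_D}(\beta_M)^{o(D,M)}.$$
In the situation of $(c)$ we use only the factor $M=L$ for $D_0$. For $M\neq L$ we may multiply $\beta_M$ by a norm from $L$ and compensate in $\beta_L$, so we may assume that $v(\beta_M)$ is positive and bounded. Multiplying $\mu$ by an element of $\Nm_{L/K}(L^*)$ changes only the $\beta_L$, and does not affect the claim. As $v(\nu_D)-v(\mu)$ is bounded, we can make $v(\mu)$ and all the $v(\beta_L)$ exceed any given bounded quantity, while keeping them bounded.

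Each $\beta_M$ is now a product of uniformisers of $M$. Each uniformiser of $M$ is the norm of a uniformiser of a totally ramified extension of degree $N/e(M/K)$. Therefore
\begin{equation}\label{factor}
\nu_D=\prod_j\Nm_{M_j/K_D}(-w_j)^{m_j},\qquad e(M_j/K)=N,\quad o(D,M_j)\mid m_j\mid h,
\end{equation}
where $w_j$ is a uniformiser of $M_j$ and the degrees $[M_j:K]$ are bounded. The factors coming from $\beta_L$ have $m_j=1$. So the number of factors with $m_j>1$ is bounded independently of our choice of $v(\mu)$.

Let $\varpi$ be a uniformiser of $K$. We look for $\phi$ in the form $u\circ\phi=c_0w^{a_0}f/g$. Here $f$ and $g$ are polynomials in $Z=w^N/\varpi$ with integral coefficients and constant term $1$, whose leading terms are $\nu_D^{-1}w^{Nv(\nu_D)}$ for $D=D_0$ and $D=D_\infty$, respectively. All their roots have $v(w)=1/N$, so $(a)$ holds. Put
$$P_{D_0}=f,\qquad P_{D_\infty}=g,\qquad P_D=g-u_D^{-1}c_0w^{a_0}f.$$
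For every $D$ the polynomial $P_D$ has constant term $1$ and leading term $\nu_D^{-1}w^{Nv(\nu_D)}$. Let $k_D$ and $k_j$ be the residue fields of $K_D$ and $M_j$. We ask for $f,g$ and units $\epsilon_j$ of $M_j$ such that for every $D$
\begin{equation}\label{system}
P_D\approx\prod_j\Nm_{M_j/K_D}\Big(1-\frac{w}{\epsilon_jw_j}\Big)^{m_j}\ \text{at $v_{1/N}$},\qquad
\prod_j\Nm_{k_j/k_D}(\overline\epsilon_j)^{m_j}=1.
\end{equation}
We also ask that the images of the reductions of the $(\epsilon_jw_j)^N/\varpi$ under the $k$-embeddings $k_j\to\overline k$ be pairwise distinct, as $D$, $j$ and the embedding vary. These are conditions on the reductions of $f$, $g$ and the $\epsilon_j$. They define a locally closed $k$-subvariety of the product of an affine space with the Weil restrictions of $\mathbb G_m$ from the fields $k_j$.

This is a form of the variety $Y$ of Notation \ref{geometric}, with $W=w/\varpi^{1/N}$. Indeed over $\overline k$ we get one pair of equations for each $D$ and each $k$-embedding of $k_D$, that is, for each inertia orbit of parts. The $W_{il}$ are constant multiples of the conjugates of the $\overline\epsilon_j$. Inertia multiplies the reduction $\theta_i$ of $u_D^{-1}c_0\varpi^{a_0/N}$ by the numbers $\zeta^{a_0}$ with $\zeta^N=1$ as it moves $D$. This gives the condition on the $\theta_i$, and shows that $e(M_j/K_D)=N_i$. The leading coefficients are compatible by (\ref{factor}). We choose $v(\mu)$ so large that Lemma \ref{irreducible} applies. Then our variety is geometrically irreducible, and it is defined by a bounded number of equations and inequations of bounded degree in a bounded number of variables. By \cite{LW} it has a $k$-point once $|k|$ exceeds a bounded number $q_0$.

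Lift such a point. The reductions of $f$ and $g$ are coprime, so $\phi$ has good reduction at $v_{1/N}$. Hence by (\ref{system}) the discs above $B(D)$ on which $v(w)=1/N$ are the $K_D$-conjugates of the discs $\{w\approx\epsilon_jw_j\}$, and their degrees are the $m_j$. The $[M_j:K_D]$ conjugates of such a disc are distinct, so its stabiliser is $\Gamma_{M_j}$. This proves $(b)$ and $(c)$.
\end{proof}

\section{Patching}

In this section assume that $|k|\geq q_0(n,h)$. Then Proposition \ref{piece} applies over every finite extension of $K$, too.

\begin{rem}\label{glue} Let $\phi_1,\phi_2$ be analytic functions on an open annulus with coordinate $s$, both $\approx cs^m$, where $p\nmid m$. The binomial series gives $\phi_i=cs_i^m$ with $s_i\approx s$. Both $s_i$ are coordinates, so there is an automorphism of the annulus, preserving $v(s)$, which carries $\phi_1$ to $\phi_2$. We will use such automorphisms to glue maps to $\PP^1$ without changing them.

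In each case the glued source will be a smooth compact Hausdorff analytic curve without boundary. So it is a projective curve, and the glued map is algebraic. Over the completion of $\overline K$ the source will be a tree, covered by open subsets of the line. The genus is the sum of the first Betti number and the genera of the residue curves, so it is zero (see sections 3.4 and 4.3 of \cite{Be}). The source will also have a rational point, so it is $\PP^1_K$.
\end{rem}

\begin{defn}\label{removable} Let $\phi:\PP^1_K\to\PP^1_K$ be non-constant. A closed point is \emph{bad} if $\phi^*\alpha$ is ramified there. That is, it lies above some $b\in\Sigma$, and its ramification index does not kill the restriction of $\chi_b$ to its residue field.

A \emph{side} is a set $D$ of the form $\fs$ or $\fs^c$, where $\fs$ is a cluster. We put $\tau_D=t-z(\fs)$ in the first case and $\tau_D=(t-z(\fs))^{-1}$ in the second, and $A(D)=A(\fs)$ in both. A \emph{removable disc} of type $D$ is an open subset of the source, isomorphic to a disc $\{v(s)>0\}$ over a finite extension $M|K_D$, such that
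\begin{enumerate}
\item[$(i)$] the number $h\,e(L/K)$ divides $e(M/K)$,
\item[$(ii)$] some annulus $\{0<v(s)<\delta\}$ is mapped into $A(D)$, and on it $\tau_D\circ\phi\approx cs^m$, where $c\in M^*$, $v(c)\in v(L^*)$ and $o(D,M)\mid m\mid h$.
\end{enumerate}
Suppose that in Proposition \ref{piece} the Gauss point $v(u)=\rho$ lies on the tree spanned by $\Sigma^+$. Then every non-empty part $D$ is a side, and $B(D)=\{v(\tau_D)>\rho'\}$ with $\rho'\in v(L^*)$. So by Weierstrass preparation the discs in part $(b)$ satisfy $(ii)$. Those with $m=1$ contain no bad points, since $o(D,M)=1$ for them.
\end{defn}

\begin{lemma}\label{remove} Let $\phi:\PP^1_K\to\PP^1_K$ map two rational points to $0$ and $\infty$. Assume that its bad points lie in finitely many disjoint removable discs which avoid these two points. Then there is such a map with no bad points.
\end{lemma}
\begin{proof} Let $U$ be one of the discs, with $D,M,s,c,m$ as above. We will find a map $\phi'$ on $U$ with $\tau_D\circ\phi'\approx cs^m$ near the boundary, whose bad points lie in finitely many disjoint removable discs with types strictly contained in $D$. By Remark \ref{glue} we can then cut out $\phi$ on $U$ and glue in $\phi'$. This process terminates, so the lemma will follow.

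If $|D|=1$, define $\phi'$ by $\tau_D\circ\phi'=cs^m$. Only the point $s=0$ can lie above $\Sigma$, and it is not bad because $o(D,M)\mid m$.

If $|D|>1$, then $A(D)$ ends, on the side of $D$, at a proper $\Gamma_M$-stable cluster $\fp$. One direction at $\fp$ is $D_0=\Sigma^+-D$, and the others are strictly contained in $D$. We work over $M$ and normalise $v$ so that $v(M^*)=\mathbb Z$. By $(i)$ we have $v(L^*)\subseteq h\mathbb Z$, and the extension $LM|M$ is unramified by Abhyankar's lemma. Since the residue field has more than $n+1$ elements, there is a $z\in M$ with $v(z-b)=\rho(\fp)$ for every $b\in\fp$. Put $u=\ell_{D_0}/(\xi_0-z\xi_1)$, and let $\rho$ be the value of $v(u)$ at the branch point $\fp$. The parts of Notation \ref{vertex} are the directions at $\fp$ and $D_\infty=\emptyset$. On $A(D)$ we have $u\approx\kappa/\tau_D$ with $\kappa\in M^*$. The numbers $\rho$, $v(\kappa)$ and $v(c)$ lie in $v(L^*)$, so they are divisible by $m$. Hence there is a $\beta\in M^*$ such that $c_0=\kappa/(c\beta^m)$ has valuation $\rho-m$.

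Take $N=1$, $c_1=c_0$ and $\mu=1$. Then $a_0=a_1=m$ and $\nu_{D_0}=\nu_{D_\infty}=1$. For any other part $D'$ the element $\nu_{D'}$ has valuation $m$. Over $M$ the group $\cN(D')$ contains all units, as they are norms from $LM$, and it contains all $m$-th powers, as $D'\subset D$. So it contains $\nu_{D'}$.

Let $\phi'$ be the map given by Proposition \ref{piece}, and put $s=\beta/w$. The part of $U$ where $v(w)>1$ is an annulus along the boundary. It is mapped into $A(D)$, and $\tau_D\circ\phi'\approx cs^m$ on it. The part where $v(w)<1$ is mapped to $B(D_\infty)$, which does not meet $\Sigma$. By $(c)$ the discs above $B(D_0)$ with $v(w)=1$ contain no bad points. The other discs whose image meets $\Sigma$ are removable, and their types are strictly contained in $D$.
\end{proof}

Together with Lemma \ref{curvepath} and Proposition \ref{necessity}, the next result completes the proof of Theorem \ref{main}.

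\begin{thm} Condition $(iii)$ of Theorem \ref{main} implies condition $(i)$.
\end{thm}
\begin{proof} Let $S_0,\ldots,S_l$ be a chain from the initial to the final state, where $S_{i-1}$ and $S_i$ are linked at $\fp_i$. Being linked at a given cluster is transitive, so we may assume that $\fp_i\neq\fp_{i+1}$. The chain defines a walk from $0$ to $\infty$ on the tree spanned by $\Sigma^+$, which runs from $\fp_i$ to $\fp_{i+1}$ through the annulus of $S_i$. By the \emph{stops} of the walk we mean its visits to the $\fp_i$, and its visits to the points inside the annuli $A(\fs)$ of $S_1,\ldots,S_{l-1}$ where $v(t-z(\fs))$ is an integer. The stops cut the walk into \emph{steps}. Put $N=h\,e(L/K)$.

Consider a step belonging to the state $(\fs,c)$. Choose the sign in $\tau=(t-z(\fs))^{\pm1}$ so that $v(\tau)$ decreases along the step, say from $\rho'$ to $\rho''$. For the first and the last step one of these numbers is infinite and we disregard it. For the other steps $\rho'-\rho''\leq1$. Choose a representative $\widetilde c\in K^*$ of $c^{\pm1}$ such that the integers
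\begin{equation}\label{slopes}
N(\rho'-v(\widetilde c))\quad\text{and}\quad N(\rho''-v(\widetilde c))
\end{equation}
are positive, prime to $p$ and at most $4hN$. This is possible, because $v(\widetilde c)$ can be moved by multiples of $h$, and $p$ is odd and prime to $hN$: one of the three largest values which make them positive will do.

At each stop we choose a coordinate $u$, and let $\rho$ be the value of $v(u)$ there. Inside an annulus we take $u=\tau$. At $\fp_i$ we take $u=\ell/\ell'$, where $\ell$ and $\ell'$ are the forms of the directions by which the walk arrives and leaves. If the walk turns back, so that these directions are equal, we take instead $\ell'=\xi_1$ when the direction is a child, and $\ell'=\xi_0-z(\fp_i)\xi_1$ when it is not. There are $\kappa_0,\kappa_1\in K^*$ such that $u\approx\kappa_0\tau$ on the incoming step and $u\approx\kappa_1\tau^{\varepsilon}$ on the outgoing step. Here $\varepsilon=-1$ if the walk turns back, and $\varepsilon=1$ otherwise. Put $c_0=\kappa_0\widetilde c$ and $c_1=\kappa_1\widetilde c^{\,\varepsilon}$, each with the $\widetilde c$ of its own step. Then $a_0$ and $\varepsilon a_1$ are among the integers (\ref{slopes}).

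We claim that $\nu_D\in\cN(D)$ for all $D$, for a suitable $\mu$. Inside an annulus the only parts are $D_0$ and $D_\infty$, and $c_0/c_1\in K^{*h}$, so $\mu=1$ works. At $\fp_i$ the non-empty parts are the directions. On the two steps $\ell_D/\ell'$ is $\approx$ a fixed multiple of $u$, $1$ or $u-u_D$, according as $D$ is $D_0$, $D_\infty$ or neither. Substitute $u=c_0w^{a_0}$ on the first step and $u=c_1w^{a_1}$ on the second. The ratio of the two leading coefficients is $\nu_D/\mu$. By Remark \ref{meaning} it is also $\gamma_D(S_{i-1})/\gamma_D(S_i)$ modulo $\cN(D)$, up to a factor in $K^*$ which comes from $\ell'$ and does not depend on $D$. So the claim holds because the two states are linked.

Number the stops in order, and let $\phi_j$ be the map which Proposition \ref{piece} attaches to the $j$-th. On the step between the $j$-th stop and the next, both $\tau\circ\phi_j$ and $\tau\circ\phi_{j+1}$ are $\approx$ monomials with the same coefficient $\widetilde c$, and with the exponents (\ref{slopes}). Replace $\phi_j(w)$ by $\phi_j(w^{n_j})$, where the $n_j$ are products of these exponents, chosen so that the two exponents become equal on every step. Then the numbers $r_j=1/(Nn_j)$ decrease, and $\tau\circ\phi_j$ and $\tau\circ\phi_{j+1}$ are $\approx$ the same monomial on $\{r_{j+1}<v(w)<r_j\}$. Its exponent is prime to $p$.

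Restrict $\phi_j$ to $\{r_{j+1}<v(w)<r_{j-1}\}$. For the first and the last stop omit the missing bound, so that these domains contain $0$ and $\infty$, respectively. By Remark \ref{glue} these maps glue to a map $\PP^1_K\to\PP^1_K$ which sends two rational points to $0$ and $\infty$. Its points above $\Sigma$ lie in the preimages under $w\mapsto w^{n_j}$ of the discs in part $(b)$ of Proposition \ref{piece}. Those discs are removable by our choice of $N$. As $p\nmid n_j$, each preimage is a disjoint union of base changes of such a disc to finite extensions, and these are removable, too.

By Lemma \ref{remove} there is a $\phi$ sending rational points to $0$ and $\infty$ such that $\phi^*\alpha$ is unramified. This class is constant, and it is zero because the fibre of $X$ above $0$ has a rational point. So $\phi$ lifts to a morphism $\PP^1_K\to X$. It meets the fibres through $x$ and $y$ in rational points, and these fibres are projective spaces.
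\end{proof}

\section{$R$-equivalence versus $H$-equivalence}

Since $X$ is geometrically simply connected, by Theorem 1.1 of \cite{Pa} $H$-equivalence is the same as Brauer equivalence on $X(K)$.

\begin{proof}[Proof of part $(a)$ of Theorem \ref{compare}] Assume that $x$ and $y$ are Brauer equivalent. Let $\langle\chi_b,\cdot\rangle$ be the character of $K(b)^*$ attached to $\chi_b$ by local class field theory. Let $n_b$ be integers, indexed by the Galois orbits in $\Sigma$, such that $\sum n_b\langle\chi_b,\cdot\rangle$ vanishes on $K^*$. Then the class $\sum n_b\operatorname{Cor}_{K(b)/K}(\chi_b,t-b)$ is unramified outside $\Sigma$ and vanishes at $\infty$. At each $b$ its residue is a multiple of that of $\alpha$, so its pull-back lies in $\Br(X)$. Therefore it vanishes at $0$, that is, $\sum n_b\langle\chi_b,-b\rangle=0$. By duality there is a $\mu\in K^*$ with $\langle\chi_b,-b/\mu\rangle=0$ for every $b$.

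The clusters containing $0$ are rational and form a chain from $\{0\}$ to $\Sigma\cup\{0\}$. By Theorem \ref{main} and Remark \ref{meaning} it is enough to link $(\fs,\mu)$ with $(\fp,\mu)$, where $\fs$ is one of them and $\fp$ is its parent. These states have the same value in the directions $\fs$ and $\fp^c$. For another child $D$ the ratio of the values is $\nu=(z(\fs)-z(D))/\mu$. For every $b\in D$ we have $\nu\approx-b/\mu$, and so $\langle\chi_b,\nu\rangle=0$. We must deduce that $\nu\in\cN(D)$.

If $\Sigma\subset K$, then $\nu$ is a norm from the compositum $M$ of the $L_b$ with $b\in D$, and $o(D,M)=1$. If $L|K$ is cyclic, let $\sigma\in\Gal(L|K_D)$ be the Artin symbol of $\nu$. Its Artin symbol over $K(b)$ is the transfer $\sigma^{[K(b):K_D]}$. The transfer is surjective, so its composition with $\chi_b$ is a character of the same order as $\chi_b$, and it kills $\sigma$. Hence $\sigma$ is an $o(D,K_D)$-th power. So $\nu$ is the product of an $o(D,K_D)$-th power and a norm from $L$.
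\end{proof}

\begin{notn} Let $F$ be a field of characteristic zero and let $a\in F^*$. Let $P\in F[t]$ be monic and separable of even degree, with $P(0)\neq0$, and such that $\sqrt a\notin F(b)$ for every root $b$. Let $X_{a,P}$ be the standard smooth projective conic bundle
$$y_1^2-ay_2^2=P(t).$$
Its degenerate fibres lie above the roots $b$ of $P$, and $L_b=F(b,\sqrt a)$.
\end{notn}

\begin{lemma}\label{torsor} Assume that $-b$ is a norm from $L_b$ to $F(b)$ for every root $b$. Then the fibres of $X_{a,P}$ above $0$ and $\infty$ have rational points, and all these points lift to the same universal torsor. If $F$ is a local or a global field, they are rationally equivalent.
\end{lemma}
\begin{proof} The value $P(0)$ is a norm from $F(\sqrt a)$ and $P$ is monic, so both fibres have points. Away from the degenerate fibres the universal torsor trivial above $\infty$ is a $\mathbb G_m$-torsor over $X_{a,P}\times_{\PP^1}V$ (see section 2.6 of \cite{CS2}, or Lemma 2.1 of \cite{STZ}). By assumption $V$ has a rational point with $(\xi_0,\xi_1)=(0,1)$. The last claim holds because for a geometrically rational surface over such a field the group $A_0$ injects into the first Galois cohomology of the N\'eron--Severi torus (see \cite{CT}).
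\end{proof}

In the next lemma an annulus acts as a barrier to paths. This was suggested by the quadric fibrations of Parimala and Suresh \cite{PS}. The fibres behind the barrier then impose a norm condition which the Brauer group does not see.

\begin{lemma}\label{barrier} Let $p$ be odd and let $K(\sqrt a)|K$ be unramified of degree two. Let $d\in K$ and let $\delta$ be irrational. Assume that the roots of $P$ with $v(b-d)>\delta$ form two conjugate pairs, which generate the two ramified quadratic extensions $K_1,K_2$ of $K$. Assume also that $P\approx c(t-d)^4$ where $v(t-d)=\delta$, with $v(c)$ odd. Let $(F:G)$ be as in Lemma \ref{curvepath} for $X=X_{a,P}$.

If $v(F/G-d)<\delta$ at one point of $\PP^1(K)$, then this holds at every point of $\PP^1(K)$, and the parity of $v(F-dG)$ is constant on $K^2-\{0\}$.
\end{lemma}
\begin{proof} Choose any basis of $K^2$ one of whose members satisfies the inequality, and let $\phi=F/G$ in the corresponding coordinate. Suppose that $v_r(\phi-d)=\delta$ for some $r$. Then $r$ is irrational, and $\lambda_r(P\circ\phi)=c\,\lambda_r(\phi-d)^4$ has odd valuation. This is impossible, since $P\circ\phi$ is a norm from $K(\sqrt a)(w)$. By continuity $v(\phi-d)<\delta$ on the whole segment $[0,\infty]$. This gives the first claim, so our basis is in fact arbitrary.

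Let $D$ be the set of the four roots. For $b\in D$ we have $F-bG\approx F-dG$ at every $v_r$. By Lemmas \ref{curvepath} and \ref{key} the ratio of the values of $F-dG$ on the two basis vectors lies in $\cN(D)$. It remains to see that $\cN(D)$ consists of elements of even valuation, and for this it is enough to show that $o(D,M)=1$ implies $\sqrt a\in M$. If $o(D,M)=1$, then both $MK_1$ and $MK_2$ contain $\sqrt a$. If $M$ did not, the first inclusion would force $K_2\subseteq M$, contradicting the second.
\end{proof}

\begin{proof}[Proof of part $(b)$ of Theorem \ref{compare}] Let $a$ be a non-square unit, let $\varpi$ be a uniformiser, and put
$$P=(t-1)(t-\varpi^2)\big((t-\varpi)^2-\varpi^3\big)\big((t-\varpi)^2-a\varpi^3\big).$$
Every root $b$ has even normalised valuation in $K(b)$, and $L_b|K(b)$ is unramified. By Lemma \ref{torsor} there are rationally equivalent points $x,y$ of $X_{a,P}$ above $0,\infty$. They are Brauer equivalent, and so $H$-equivalent.

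If they were $R$-equivalent, they would lie on one rational curve by \cite{Ko2}. Let $(F:G)$ be its projection. Lemma \ref{barrier} applies with $d=\varpi$ and $1<\delta<3/2$, so $v(F-\varpi G)$ has constant parity. By Lemma \ref{curvepath} so does $v(F-G)$, where it is finite. But $(t-\varpi)/(t-1)$ has valuation $1$ at $t=0$ and valuation $0$ at $t=\infty$.
\end{proof}

\section{The Homotopy Section Principle for rational surfaces}

In this section $K$ is a number field.

\begin{lemma}\label{homotopy} Let $X$ be a smooth projective geometrically rational surface over $K$. If $x,y\in X(K)$ are rationally equivalent, and $R$-equivalent over every real completion, then they are $H$-equivalent.
\end{lemma}
\begin{proof} The evaluation of torsors under tori factors through rational equivalence (Proposition 12 of \cite{CS1}), so $x$ and $y$ lift to a common universal torsor $\mathcal T$. The space $\mathcal T(\mathbb C)$ is $2$-connected, because $X(\mathbb C)$ is simply connected and $\pi_2(X(\mathbb C))$ maps isomorphically onto the fundamental group of the torus. So the first two geometric \'etale homotopy groups of $\mathcal T$ vanish. By Theorem 7.6 of \cite{Pa} the lifts have the same homotopy fixed point in the second Postnikov piece, and by functoriality so do $x$ and $y$. By Proposition 12.3 of \cite{Pa} such points are $H$-equivalent as soon as they are $H$-equivalent at the real places.
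\end{proof}

\begin{notn}\label{example} Choose a finite place $v_0\nmid2$ and an $a\in K^*$ which is a non-square unit at $v_0$. Choose an $a'\in K^*$ which is a uniformiser at $v_0$, and a square at the places which divide $2$ or ramify in $K(\sqrt a)$. Put
$$K_1=K_3=K(\sqrt{a'}),\qquad K_2=K(\sqrt{aa'}),\qquad L=K(\sqrt a,\sqrt{a'}).$$
Let $T$ be the set of places $v$ such that $L\otimes K_v$ is a field. It is finite and contains $v_0$. Every $v\in T$ is finite and odd, the extension $K_v(\sqrt a)$ is unramified, and $K_1,K_2$ give the two ramified quadratic extensions of $K_v$. For $v\notin T$ one of $K(\sqrt a)$, $K_1$ and $K_2$ embeds in $K_v$.

For $v\in T$ choose $d_v\in K_v^*$, a uniformiser if $v=v_0$ and a unit otherwise. By weak approximation in $L$ there are $b_j\in K_j$ with $-b_j\in\Nm_{L/K_j}(L^*)$ and
$$v(b_1/d_v-1)=v(b_2/d_v-1)=3/2,\qquad v(b_3/d_v-1)=1/2\qquad(v\in T).$$
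Indeed elements of $K_j\otimes K_v$ with these properties have even normalised valuation, so their negatives are local norms. Put $Q_j=\Nm_{K_j/K}(t-b_j)$ and $P=Q_1Q_2Q_3$, and let $X=X_{a,P}$. By Lemma \ref{torsor} there are rational points $x,y$ above $0,\infty$, and they are rationally equivalent.
\end{notn}

\begin{prop}\label{locally} The points $x,y$ are $R$-equivalent over every completion of $K$.
\end{prop}
\begin{proof} Let $v\in T$. Then $b_j/d_v=\beta_j^2$ for some $\beta_j\in K_j\otimes K_v$, and
$$P(d_vw^2/a)=(d_v/a)^6\prod_j\Nm_{K_j/K}(w^2-a\beta_j^2)$$
is a norm from $K_v(\sqrt a)[w]$. So the map $t=d_vw^2/a$ lifts to $X$ and joins the fibres through $x$ and $y$.

For the other places it is enough to prove $R$-equivalence over the three quadratic subfields of $L$. We use that the set of $R$-equivalence classes is a birational invariant. Over $K(\sqrt a)$ the surface is rational. Over $K_2$ the polynomials $Q_1,Q_3$ are norms from $L[t]$, so $X$ is birational to a quadric with a rational point. Over $K_1$ the polynomial $Q_2$ is a norm, so $X$ is birational over $\PP^1$ to the Ch\^atelet surface $X_{a,Q_1Q_3}$. By Lemma \ref{torsor} its points above $0$ and $\infty$ lift to the same universal torsor. On a Ch\^atelet surface such points are $R$-equivalent (Theorem 8.5 of \cite{CSS}).
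\end{proof}

\begin{prop}\label{notglobally} The points $x,y$ are not $R$-equivalent over $K$.
\end{prop}
\begin{proof} For $v\in T$ choose an irrational $\delta_v$ between $v(d_v)+1/2$ and $v(d_v)+3/2$. Then Lemma \ref{barrier} applies over $K_v$, because $c=Q_3(d_v)$ has valuation $2v(d_v)+1$. Let $\Omega$ be the set of non-zero $(\xi_0,\xi_1)\in K^2$ such that
\begin{enumerate}
\item[$(i)$] $\xi_0-b_j\xi_1\in\Nm_{L/K_j}(L^*)$ for $j=1,2$,
\item[$(ii)$] $v(\xi_0/\xi_1-d_v)<\delta_v$ for every $v\in T$,
\item[$(iii)$] $\sum_{v\in T}v(\xi_0-d_v\xi_1)$ is even.
\end{enumerate}
Let $(F:G)$ be as in Lemma \ref{curvepath}, whose first claim is valid over any field of characteristic zero. By that claim and Lemma \ref{barrier}, if one value of $(F,G)$ on $K^2-\{0\}$ lies in $\Omega$, then all of them do. Since we may rescale $(F,G)$, the points of $X(K)$ whose image in $\PP^1$ has a representative in $\Omega$ form a union of $R$-equivalence classes. This union contains $y$, as $(1,0)\in\Omega$.

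Suppose that it contains $x$, so that $(0,\mu)\in\Omega$ for some $\mu\in K^*$. By $(i)$ and the choice of the $b_j$ the quaternion algebra $(a,\mu)$ splits over $K_1$ and $K_2$. It also splits over $K(\sqrt a)$, so it splits at every $v\notin T$. At $v\in T$ its Hilbert symbol is $(-1)^{v(\mu)}$. By the reciprocity law $\sum_{v\in T}v(\mu)$ is even. Then $\sum_{v\in T}v(d_v\mu)$ is odd, which contradicts $(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}] Rational equivalence and $R$-equivalence are birational invariants of smooth projective surfaces. So by Lemma \ref{homotopy} and Propositions \ref{locally} and \ref{notglobally} we only need to show that $X$ is birational to a del Pezzo surface of degree two.

The points at infinity of the affine conics form two disjoint conjugate sections $E_1,E_2$ of $X$, of self-intersection $-3$. Together with two fibres they form an anticanonical divisor. Blow up $x$ and $y$, and contract the strict transforms of the fibres through them. On the resulting surface $X'$ the divisor $E_1+E_2$ is anticanonical, with $E_i^2=-1$ and $E_1E_2=2$. By the Nakai--Moishezon criterion $X'$ is a del Pezzo surface of degree two, unless some irreducible curve $C$ over $\overline K$ is disjoint from $E_1\cup E_2$.

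Such a curve has a positive degree $m$ over $\PP^1$. Its transform on $X$ avoids $E_1\cup E_2$, and meets the fibres above $0$ and $\infty$ only in $x$ and $y$. Consider $\eta=y_1+\sqrt a\,y_2$ as a section of $\mathcal O(3)$ on this curve. Its norm to $\PP^1$ is a polynomial of degree $3m$ dividing $P^m$, with constant term $\eta(x)^m$ and leading coefficient $(\eta/t^3)(y)^m$. So a positive power of $\eta(x)/(\eta/t^3)(y)$ lies in the group generated by the negatives of the roots of $P$. But by moving $x$ in its fibre we can multiply $\eta(x)$ by any element of norm one in $K(\sqrt a)$, and these form a group of infinite rank. So for a suitable $x$ there is no such curve.
\end{proof}

\end{document}
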